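\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\re}{Re}

\title[Nonnegative curvature without smooth convex functions]
{Nonnegatively curved manifolds without smooth convex functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge4$ we construct a complete smooth metric of nonnegative sectional curvature on $\R^n$ for which all differentiable convex functions are constant. The curvature is positive almost everywhere. Thus the smoothing theorem of Greene and Wu does not extend from positive to nonnegative curvature. In the proof, closed geodesics impose constraints on the gradient of every convex function and force it to have the singularities of a distance function.
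\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a connected, complete, noncompact Riemannian manifold $M$ with a $C^\infty$ metric. A function $u:M\to\R$ is \emph{convex} if it is convex along every geodesic, and it is an \emph{exhaustion} if its sublevel sets are compact. Cheeger and Gromoll \cite{CG} proved that $M$ carries a convex exhaustion whenever its sectional curvature is nonnegative. This is the starting point of the soul theorem.

Their function is built from distance functions and is in general only Lipschitz. In 1976, Greene and Wu \cite{GW76} showed that, if the curvature is positive, it can be replaced by a $C^\infty$ convex exhaustion. Their work left two questions open in nonnegative curvature.
\begin{itemize}
\item Does $M$ always carry a smooth convex exhaustion?
\item Can a convex function on $M$ be approximated by smooth convex functions, at least on compact sets?
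\end{itemize}
To our knowledge neither has been answered since; the known results are recalled in Section \ref{sub:known}. We show that both answers are negative, even if ``smooth'' is weakened to ``differentiable''.

\begin{theorem}[Nonexistence of differentiable convex functions]\label{t:main}
For every $n\ge4$ there is a complete $C^\infty$ Riemannian manifold $M$, diffeomorphic to $\R^n$, on which every differentiable convex function is constant, and whose sectional curvature is nonnegative everywhere and positive outside a closed set of measure zero.
\end{theorem}

The obstruction is already present on a compact part of $M$, and it also affects convex sets. We call a set convex if it contains all minimizing geodesics between its points.

\begin{theorem}[Failure of approximation]\label{t:approx}
The manifold $M$ of Theorem \ref{t:main} can be chosen with the following further properties.
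\begin{enumerate}[\rm(i)]
\item For every nonconstant convex function $f$ on $M$ there are a compact set $K$ and $\eps>0$ such that no differentiable convex function $u$, defined in a neighborhood of $K$, satisfies $|u-f|\le\eps$ on $K$.
\item In $M\times\R$ there are a compact convex set $C$ with nonempty interior and a neighborhood $U$ of $C$ such that no compact convex domain $C'$ with $C^1$ boundary satisfies $C\subset C'\subset U$.
\end{enumerate}
\end{theorem}

\begin{remark}[On the dimension and the regularity of the metric]
The construction needs $n\ge4$ and uses cutoff functions. It says nothing about three-manifolds or about real analytic metrics.
\end{remark}

Both theorems follow from a more precise statement, which locates the singularities.

\begin{theorem}[Rigidity of the convex functions on $M$]\label{t:structure}
For every $n\ge4$ there are a $C^\infty$ Riemannian $n$-manifold $M$, a divergent sequence of points $Q_j\in M$ and compact sets $K_j\ni Q_j$ with the following properties.
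\begin{enumerate}[\rm(T1)]
\item\label{T1} {\bf Geometry.} $M$ is complete and diffeomorphic to $\R^n$. Its sectional curvature is nonnegative, and it is positive outside a closed set of Hausdorff dimension at most $3$.
\item\label{T2} {\bf Growth.} Every nonconstant convex function on $M$ is an exhaustion.
\item\label{T3} {\bf Contact with a distance function.} Each $Q_j$ is the vertex of a flat, totally geodesic, two-dimensional sector on which every convex function on $M$ depends only on the distance to $Q_j$.
\item\label{T4} {\bf Singularity at the vertex.} If $u$ is convex in a neighborhood of $K_j$ and differentiable at $Q_j$, then $\nabla u(Q_j)=0$.
\end{enumerate}
\end{theorem}

\subsection{Smoothing of convex and semiconcave functions}\label{sub:known}

In Euclidean space convolution preserves convexity. On a manifold, the Riemannian convolution of Greene and Wu \cite{GW73,GW79} turns a convex function into smooth functions with $D^2u\ge-\eta$, where $\eta>0$ is as small as one likes. Strict convexity absorbs this loss, which is how positive curvature is used in \cite{GW76}. In nonnegative curvature one has to work with the loss; see \cite{Hu} for a recent instance.

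Some results without loss are known. Azagra and Ferrera \cite{AF} obtained $C^1$ convex approximations in nonpositive curvature, and Azagra \cite{A} studied the passage from approximation on compact sets to global approximation. Guijarro \cite{Gu} proved that in nonnegative curvature thin tubes around a soul are convex. In the other direction, Smith \cite{S} gave flat examples in which global approximation by smoother convex functions fails. Flat examples cannot answer the two questions above: on a complete noncompact flat manifold convolution is available, and the squared distance to a soul is a smooth convex exhaustion.

A different regularization was studied by G\'en\'erau, Oudet and Velichkov \cite{GOV}. On a compact manifold they minimize $\int(|\nabla u|^2-mu)$ under the constraints $|\nabla u|\le1$ and $u(b)=0$. For large $m$ the minimizer is $C^{1,1}$ away from $b$, and its semiconcavity constant exceeds that of the distance function $d_b$ by an arbitrarily small $\eta$ \cite[Proposition 6.1]{GOV}. It coincides with $d_b$ outside a set which contains the cut locus and shrinks to it as $m\to\infty$.

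Our argument has a parallel in that paper. There, a convex constraint on the gradient and a large parameter pin a function to a distance function, closer and closer to the singular set of the latter. One-sided second order bounds then carry information on gradients to the limit. Here a similar mechanism acts as an obstruction. A whole sequence of increasingly tight gradient constraints is built into one metric, so that every convex function obeys all of them and no room is left in which to round off the singularity.

\subsection{Proof of Theorem \ref{t:structure} and plan of the paper}

The manifold $M$ will be a convex hypersurface in $\Omega\times\R^{n-1}$, where $\Omega$ is a nonnegatively curved half-strip.

\subsubsection{Part I. Bounded convex functions on a strip}
We write $(t,y)$ for the coordinates on $\Omega:=(0,\infty)\times(-1,1)$. A smooth function is called \emph{strictly convex} if its Hessian is positive definite.

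\begin{proposition}[The strip]\label{p:strip}
There is a smooth metric $N(t,y)^2dt^2+dy^2$ on $\Omega$, with $\frac12\le N\le1$ and nonnegative curvature, such that the following holds.
\begin{enumerate}[\rm(a)]
\item For some $\lambda>0$, the function $h:=y^2+e^{y^2-\lambda t}$ is strictly convex.
\item There are points $q_j$ with $t(q_j)\to\infty$, and open Euclidean discs $B_j\subset\{h<\frac14\}$ centered at $q_j$, on which $N=1$.
\item Each $B_j$ has an open sector $\Sigma_j$ with vertex $q_j$ with this property. For every $p\in\Sigma_j$ and each of the two unit vectors $e\perp p-q_j$, there are smooth strictly convex functions $\Phi_i:\Omega\to\R$, each bounded above, such that
\[
\nabla\Phi_i(p)\ne0\qquad\text{and}\qquad\frac{\nabla\Phi_i(p)}{|\nabla\Phi_i(p)|}\longrightarrow e\quad\text{as }i\to\infty.
\]
\end{enumerate}
\end{proposition}

In optical terms, $q_j$ is the focus of a small lens, which turns the geodesics leaving $q_j$ through $\Sigma_j$ into a beam parallel to the strip. We treat one lens in Section \ref{s:lens}, and we place infinitely many of them in $\Omega$ in Section \ref{s:strip}.

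\subsubsection{Part II. From bounded convex functions to gradient constraints}
In Section \ref{s:M} we start from $\Omega\times\mathbb S^{n-2}$, close it up near $\partial\Omega$, and select countably many great circles through a common pole. To each circle we assign one of the functions $\Phi$ from (c). Near one point of that circle we shave the sphere, by an amount which is positive exactly where $\Phi>0$. Since $\Phi$ is bounded above, the other circles are left intact. We then prove \ref{T1} and \ref{T2}.

In Section \ref{s:constraint} we show that a shaved circle imposes, at the pole, a weak form of the constraint $\langle\nabla u,\nabla\Phi\rangle\le0$ on every convex function $u$. By (c), these constraints together make $\nabla u$ radial on $\Sigma_j$. This gives \ref{T3} and \ref{T4}.

\subsection{Proof of Theorem \ref{t:main}}
Let $M$ be given by Theorem \ref{t:structure} and let $u$ be convex and nonconstant. If $u$ is differentiable at $Q_j$, then by \ref{T4} and convexity $Q_j$ is a minimum point of $u$. By \ref{T2} the minimum points form a compact set. Hence $u$ is differentiable at only finitely many of the points $Q_j$. \qed

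\subsection{Proof of Theorem \ref{t:approx}}
(i) By \ref{T2}, $f$ has a minimum point $z_0$, and $f(Q_j)>f(z_0)$ for some $j$. Choose $c$ so that the compact set $K:=\{f\le c\}$ contains $K_j$, and choose $\eps>0$ with $2\eps<f(Q_j)-f(z_0)$. A geodesic from $Q_j$ to $z_0$ lies in $K$. If $u$ is convex and differentiable near $K$, then \ref{T4} gives $u(z_0)\ge u(Q_j)$. This is incompatible with $|u-f|\le\eps$ on $K$.

(ii) Let $f$ be a convex exhaustion of $M$ (see \cite{CG}), let $c,K,\eps$ be as above, and set
\[
C:=\{(z,s):f(z)\le s\le c+1\}.
\]
Let $U:=\{(z,s):s>f(z)-\eps\}$ and suppose that $C'$ exists. On $\{f<c+1\}$ the function $u(z):=\min\{s:(z,s)\in C'\}$ is convex and satisfies $f-\eps\le u\le f$. If $u$ had two different subgradients at a point $z$, then the tangent half-space of $C'$ at $(z,u(z))$ would be contained in two different half-spaces through the origin, which is impossible. So $u$ is differentiable (see Section \ref{s:prelim}), contradicting (i). \qed

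\section{Notation and preliminary results}\label{s:prelim}

\subsection{Convex functions and subgradients}
In this section $V$ is a Riemannian manifold without boundary, not necessarily complete. We write $D^2u$ for the Hessian of $u$, and $\cB(V)$ for the set of convex functions on $V$ that are bounded above. Convexity is a local property. It is preserved by finite maxima and by pull-back under local isometries. A convex function is constant on every closed geodesic, an observation that goes back at least to \cite{BO}.

A vector $\xi\in T_zV$ is a \emph{subgradient} of a convex function $u$ at $z$ if
\[
u(\exp_zw)\ge u(z)+\langle\xi,w\rangle\qquad\text{whenever $\exp_zw$ is defined.}
\]
We use the following standard facts (see \cite{GW73} and \cite[Chapter 3]{U}). A convex function is locally Lipschitz and has a subgradient at every point. It is differentiable wherever the subgradient is unique. Subgradients are locally bounded, and a limit of subgradients at points $z_i\to z$ is a subgradient at $z$.

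\subsection{Extension and approximation}

\begin{lemma}[Extension]\label{l:ext}
Let $h_*\in\cB(V)$ and $h_*(p)<0$. Let $V'$ be an open set containing $\{h_*<0\}$, and let $\Phi\in\cB(V')$. Then some function in $\cB(V)$ coincides with $\Phi$ near $p$.
\end{lemma}

\begin{proof}
Put $c:=-h_*(p)/2$, and take $\Lambda>0$ with $\Lambda c/2>\sup\Phi$ and $-\Lambda c<\Phi(p)$. Use $\max\{\Phi,\Lambda(h_*+c)\}$ on $\{h_*<0\}$ and $\Lambda(h_*+c)$ on $\{h_*>-c/2\}$. These two open sets cover $V$ and the two functions agree on their intersection. Near $p$ the maximum equals $\Phi$.
\end{proof}

We need the approximation theorem of Greene and Wu \cite{GW76,GW79} in the following form: \emph{on any Riemannian manifold, the sum of a convex function and a smooth strictly convex function is a uniform limit of smooth strictly convex functions.} As in \cite[Section 7]{GOV}, the one-sided Hessian bound gives control of the gradients.

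\begin{lemma}[Convergence of the gradients]\label{l:smooth}
Suppose that $V$ carries a bounded smooth strictly convex function $h$. If $\Phi\in\cB(V)$ is differentiable at $p$, then there are smooth strictly convex $\Phi_i\in\cB(V)$ with $\nabla\Phi_i(p)\to\nabla\Phi(p)$.
\end{lemma}

\begin{proof}
Take $\Phi_i$ smooth and strictly convex with $|\Phi_i-\Phi-h/i|\le1/i$. Then $\Phi_i\to\Phi$ uniformly. For $w\in T_pV$ and small $s>0$,
\[
\langle\nabla\Phi_i(p),w\rangle\le\frac{\Phi_i(\exp_psw)-\Phi_i(p)}s.
\]
Letting $i\to\infty$ and then $s\to0$ gives $\limsup_i\langle\nabla\Phi_i(p),w\rangle\le\langle\nabla\Phi(p),w\rangle$. The same inequality holds for $-w$, and the claim follows.
\end{proof}

\section{Convex functions on a lens}\label{s:lens}

\subsection{Definition of the lens}
Fix a smooth even function $\chi_0:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and compactly supported in $(-2,2)$. Fix a smooth convex function $A$ with $A(r)=0$ for $r\le1$ and $A(r)=r-2$ for $r\ge3$. For $0<\alpha\le1/400$ put $\chi(\theta):=\chi_0(\theta/\alpha)$. Let $S_\alpha$ be the plane, with points $z=x_1+ix_2=re^{i\theta}$, $|\theta|\le\pi$, equipped with the metric
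\[
dr^2+J(r,\theta)^2d\theta^2,\qquad J:=r-\chi(\theta)A(r).
\]
Since $0\le A'\le1$ and $J$ is concave in $r$,
\begin{equation}\label{e:J}
\min\{r,1\}\le J\le r\qquad\text{and}\qquad0\le\frac{J_r}J\le\frac1r.
\end{equation}
The metric is smooth and complete. It is the Euclidean metric outside the closed set $\{r\ge1,\ \theta\in\operatorname{supp}\chi\}$. Its Gauss curvature $\mathcal K=\chi A''/J$ is supported in $L:=\{1\le r\le3,\ |\theta|\le2\alpha\}$, and
\begin{equation}\label{e:K}
0\le\mathcal K\le C,\qquad|\nabla\mathcal K|\le C/\alpha,
\end{equation}
with $C$ independent of $\alpha$.

We need flat coordinates beyond $L$. For $r>3$ and $|\theta|<\pi$ set
\[
Z=X+iY:=re^{i\omega(\theta)}+\zeta(\theta),\qquad
\omega(\theta):=\int_0^\theta(1-\chi),\qquad
\zeta(\theta):=2i\int_0^\theta\chi e^{i\omega}.
\]
Then $|\zeta|\le4\alpha\le1/100$, and
\begin{equation}\label{e:Z}
\partial_rZ=e^{i\omega},\qquad\partial_\theta Z=iJe^{i\omega}.
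\end{equation}
Hence $Z$ is an orientation preserving local isometry into $\mathbb C$. The set
\[
H:=\Big\{X>\frac72\Big\}=\Big\{|\omega(\theta)|<\frac\pi2,\ \ r>\frac{7/2-\re\zeta(\theta)}{\cos\omega(\theta)}\Big\}
\]
is connected. On it we have $3.4<r\le|Z|+1/100$ and $|\theta|\le\pi/2+2\alpha$. So $Z$ maps $H$ properly to the half-plane $\{\re Z>7/2\}$. It is therefore a covering, and hence an isometry onto this half-plane. For $R\ge1$ we put
\[
W_R:=\{r<R\}\cup\{z\in H:|Y|<3\}.
\]
Since $Z=r$ when $\theta=0$, the open set $W_R$ lies within bounded distance of the half-line $\{\theta=0,\ r\ge1\}$.

\subsection{Convex functions with almost angular gradient}

\begin{lemma}\label{l:lens}
Let $R\ge1$, and let $p=r_0e^{i\theta_0}$ with $0<r_0<1$ and $|\theta_0|<\alpha$. For either sign and every sufficiently small $\eps>0$, there is $\Phi\in\cB(W_R)$, smooth near $p$, such that $\nabla\Phi(p)$ is a positive multiple of $\nabla(\pm\theta+\eps r^{-2})(p)$.
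\end{lemma}

\begin{proof}
By the symmetry $\theta\mapsto-\theta$ it is enough to treat $f:=\theta+\eps r^{-2}$.

\emph{Step 1. Localization.} Let
\[
h_0:=\max\big\{0,\ r_0/2-x_1,\ |x_2|-x_1\tan2\alpha\big\}.
\]
Near any point of $S_\alpha$, either the metric is the Euclidean one or $h_0$ vanishes identically. So $h_0$ is convex and Lipschitz on $S_\alpha$. It vanishes at $p$ and on $\{\theta=0,\ r\ge1\}$, so it is bounded on $W_R$. For small $\delta>0$,
\[
\{h_0<\delta\}\subset U_0:=\{r>r_0/4,\ |\theta|<3\alpha\}.
\]
By Lemma \ref{l:ext} with $h_*=h_0-\delta$, it suffices to construct $\Phi$ on $V:=W_R\cap U_0$.

On $\{z\in H:|Y|<3\}$ we have $r|\sin\omega|\le4$, while $\omega(3\alpha)\ge\alpha$. Hence we can fix $T>R+5$ such that
\[
V_2:=\{z\in H:X>T-1,\ |Y|<3\}\subset U_0.
\]
Let $V_1:=V\setminus\{z\in H:X\ge T\}$. The open sets $V_1$ and $V_2$ cover $V$. Both $V_1$ and the rectangle $\Pi:=V_2\cap\{X<T+1\}$ lie in the compact set $\overline{U_0}\cap\{r\le T+5\}$, which does not depend on $\eps$.

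\emph{Step 2. Convexity on the compact set.} We have
\[
D^2r=JJ_r\,d\theta^2,\qquad D^2\theta=-\frac{2J_r}J\,dr\,d\theta-\frac{J_\theta}J\,d\theta^2.
\]
The kernel of $df$ is spanned by $w=\partial_r+2\eps r^{-3}\partial_\theta$. By \eqref{e:J}, uniformly on $\overline{U_0}\cap\{r\le T+5\}$,
\[
D^2f(w,w)=\frac\eps{r^4}\Big(6-\frac{4rJ_r}J\Big)+O(\eps^2)\ge\frac{2\eps}{r^4}+O(\eps^2).
\]
Take $\eps$ so small that this is positive and that $\theta_0-\eps>-\alpha$. By compactness, $D^2f+m\,df^2$ is positive definite on the same set for large $m$. This is the classical way of making $e^{mf}$ convex. Thus
\[
\Phi_0:=\max\{e^{mf}-e^{m\theta_0},0\}
\]
is convex and bounded on $V_1\cup\Pi$. Since $f(p)>\theta_0$, it is smooth near $p$ and its gradient at $p$ has the required direction.

\emph{Step 3. Continuation to infinity.} At a point of $\Pi$ where $\Phi_0>0$ we have $\theta>\theta_0-\eps>-\alpha$, so $0\le\omega<\pi/2$. At such a point \eqref{e:Z} gives
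\[
\partial_Xf=-\frac{2\eps}{r^3}\cos\omega-\frac{\sin\omega}J<0.
\]
So on the Euclidean rectangle $\Pi$ the function $\Phi_0(X,Y)$ is convex and nonincreasing in $X$. Since $\min\{X,T\}$ is concave, the function $\Phi_0(\min\{X,T\},Y)$ is convex on $V_2$. It is bounded, and it equals $\Phi_0$ on $V_1\cap V_2$. Together with $\Phi_0|_{V_1}$ it defines $\Phi$.
\end{proof}

\subsection{Fermi coordinates}
We now describe the lens in coordinates based on a geodesic parallel to the outgoing beam.

\begin{lemma}\label{l:fermi}
There are constants $\alpha_0>0$ and $C_0\ge1$ with the following property. For $\alpha\le\alpha_0$ there are a smooth function $N$ on $\R\times[-2,2]$ and a local isometry
\[
F:\big(\R\times[-2,2],\ N^2dt^2+dy^2\big)\to S_\alpha
\]
such that:
\begin{enumerate}[\rm(i)]
\item for some constant $\beta$ we have $F(t,y)=e^{-i\beta}(t+iy)$ when $t\le\frac12$;
\item for every $t_0$, the image of $\{t>t_0\}$ lies in some $W_R$;
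\item $N=1$ outside $[\frac12,4]\times[-C_0\alpha,2]$;
\item $\frac12\le N\le1$, $\ |N_y|\le C_0\alpha\ $ and $\ |N_t|\le C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta:=\int_0^{2\alpha}\chi\in(\alpha,2\alpha)$ and $\zeta_0:=\zeta(-2\alpha)$. For $\theta\le-2\alpha$ we have $\omega=\theta+\beta$, so $Z=e^{i\beta}z+\zeta_0$. Hence the formulas
\[
\Gamma(t):=e^{-i\beta}(t-2i)\quad(t\le5),\qquad
\Gamma(t):=Z^{-1}(t-2i+\zeta_0)\quad(t\ge4)
\]
agree on $[4,5]$ and define a unit speed geodesic. Let $y\mapsto F(t,y)$ be the unit speed geodesic that leaves $\Gamma(t)$ at time $y=-2$ along the left normal. The pull-back of the metric by $F$ is $N^2dt^2+dy^2$, where
\begin{equation}\label{e:jacobi}
N_{yy}=-(\mathcal K\circ F)N,\qquad N(t,-2)=1,\qquad N_y(t,-2)=0.
\end{equation}

For $t\le\frac12$, the segment $e^{-i\beta}(t+iy)$ meets $\{|\theta|\le2\alpha\}$ only where $r<1$. It is therefore a geodesic, which gives (i). For $t\ge4$ we have $F(t,y)=Z^{-1}(t+iy+\zeta_0)$, which gives (ii). In both ranges $N=1$.

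Now fix $t\in[\frac12,4]$, and let a dot denote $\partial_y$. The geodesic $F(t,\cdot)$ follows the line $e^{-i\beta}(t+iy)$ until it reaches $\theta=-2\alpha$. This happens at time
\[
y_*=-t\tan(2\alpha-\beta)\in[-5\alpha,0],
\]
and at that time $\frac12\le r\le4.1$ and $|\dot r|\le\alpha$. Along the geodesic,
\[
\ddot r=\frac{J_r}J(1-\dot r^2)\in[0,1/r].
\]
So for $y_*\le y\le y_*+\frac1{10}$ we have $\frac25\le r\le5$, $|\dot r|\le\frac12$ and
\[
\dot\theta=\frac{\sqrt{1-\dot r^2}}J\ge\frac1{10}.
\]
Hence the geodesic crosses $\{|\theta|\le2\alpha\}$ in time at most $40\alpha\le\frac1{10}$. Afterwards it is a Euclidean half-line, which sweeps an angle less than $\pi$ and does not return to this sector. Thus $\mathcal K$ and $\nabla\mathcal K$ vanish at $F(t,y)$ unless $y\in[y_*,y_*+40\alpha]$. This proves (iii).

By \eqref{e:K} and \eqref{e:jacobi}, as long as $N>0$ we have $N\le1$ and $|N_y|\le40C\alpha$. For small $\alpha_0$ this gives $N\ge\frac12$ on $[-2,2]$, so $F$ is a local isometry. Finally, $N_t$ solves
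\[
(N_t)_{yy}+(\mathcal K\circ F)N_t=-N\,\partial_t(\mathcal K\circ F)
\]
with zero data at $y=-2$. The right-hand side is bounded by $C/\alpha$ and vanishes outside an interval of length $40\alpha$. By Gronwall's inequality, $N_t$ is bounded independently of $\alpha$.
\end{proof}

\section{A strip with infinitely many lenses}\label{s:strip}

From now on $\lambda:=40C_0$. The next lemma provides the functions that isolate one lens from the others.

\begin{lemma}\label{l:h}
Suppose that a smooth function $N$ on $\Omega$ satisfies
\[
\tfrac12\le N\le1,\qquad|N_t|\le C_0,\qquad|N_y|\le\tfrac1{80}e^{-\lambda t}.
\]
Then for every $\mu\ge1$ the bounded function $h_\mu:=y^2+\mu e^{y^2-\lambda t}$ is strictly convex for the metric $N^2dt^2+dy^2$.
\end{lemma}

\begin{proof}
We have
\[
D^2t=-\frac{N_t}N\,dt^2-\frac{2N_y}N\,dt\,dy,\qquad D^2y=NN_y\,dt^2.
\]
Put $E:=e^{y^2-\lambda t}$ and $w=\lambda^{-1}w_1\partial_t+w_2\partial_y$. Then
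\[
\frac{D^2E(w,w)}E=(w_1-2yw_2)^2+2w_2^2
+\Big(\frac{N_t}{\lambda N}+\frac{2yNN_y}{\lambda^2}\Big)w_1^2+\frac{2N_y}Nw_1w_2.
\]
Since $|y|<1$, the first two terms add up to at least $\frac15(w_1^2+w_2^2)$. The remaining terms are at most $(\frac1{20}+\frac1{40}+\frac1{40})(w_1^2+w_2^2)$ in absolute value. Therefore
\[
D^2E(w,w)\ge\tfrac1{10}e^{-\lambda t}(w_1^2+w_2^2).
\]
On the other hand, $D^2(y^2)(w,w)\ge-\frac1{40}e^{-\lambda t}w_1^2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:strip}]
Fix numbers $0<y_0'<y_1<y_1'<y_2<y_2'<\dots<\frac12$. Put $T_0:=0$, and for $j\ge1$ choose successively $T_j>T_{j-1}+5$ so large that
\begin{equation}\label{e:T}
y_j^2+e^{1-\lambda(T_j-T_{j-1}-4)}<(y_j')^2.
\end{equation}
Then choose $0<\alpha_j\le\alpha_0$ with
\[
C_0\alpha_j\le\min\Big\{\tfrac1{80}e^{-\lambda(T_j+4)},\ y_j-y_{j-1}'\Big\}.
\]
Let $N_j$ and $F_j$ be given by Lemma \ref{l:fermi} for $\alpha=\alpha_j$, and define
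\[
N(t,y):=\prod_{j\ge1}N_j(t-T_j,y-y_j),\qquad q_j:=(T_j,y_j).
\]
The $j$-th factor equals $1$ outside $[T_j,T_j+4]\times[y_{j-1}',1)$. So near any point at most one factor differs from $1$. Hence $N$ is smooth, the metric has nonnegative curvature, and Lemma \ref{l:h} applies. This proves (a), with $h=h_1$.

On the open set
\[
O_j:=\{(t,y)\in\Omega:\ t>T_{j-1}+4,\ y<y_j'\}
\]
all factors except the $j$-th equal $1$. So $\widetilde F_j(p):=F_j(p-q_j)$ is a local isometry from $O_j$ into some $W_R\subset S_{\alpha_j}$. Put
\[
h_*:=h_{\mu_j}-(y_j')^2,\qquad\mu_j:=e^{\lambda(T_{j-1}+4)}.
\]
This function belongs to $\cB(\Omega)$ and is negative at $q_j$ by \eqref{e:T}. Moreover,
\[
\{h_*<0\}\subset O_j\cap\{h<\tfrac14\}.
\]
Let $B_j\subset\{h_*<0\}$ be a disc centered at $q_j$ of radius less than $\frac12$. On $B_j$ we have $N=1$, and $\widetilde F_j$ is a Euclidean motion taking $q_j$ to the origin. This proves (b).

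Let $\Sigma_j$ be the set of points of $B_j\setminus\{q_j\}$ that $\widetilde F_j$ maps into $\{|\theta|<\alpha_j\}$, and let $p\in\Sigma_j$. Apply Lemma \ref{l:lens} at $\widetilde F_j(p)$, pull the function back to $O_j$, and apply Lemma \ref{l:ext} with $h_*$. We obtain functions in $\cB(\Omega)$ that are smooth near $p$ and have nonzero gradient at $p$. As $\eps\to0$, the direction of this gradient tends to either of the two unit vectors orthogonal to $p-q_j$, according to the chosen sign. Lemma \ref{l:smooth} and a diagonal argument give (c).
\end{proof}

\section{Construction of the manifold}\label{s:M}

\subsection{The defining function}
Choose a countable dense subset of each sector $\Sigma_j$. For each of its points $p$ and each of the two vectors $e$, take a sequence as in Proposition \ref{p:strip}(c). Enumerate all the resulting pairs of a point and a function as $(p_k,\Phi_k)$, $k\ge1$. After adding a constant and multiplying by a positive number, we may assume that
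\[
\Phi_k(p_k)=0\qquad\text{and}\qquad\Phi_k\le1\ \text{ on }\Omega.
\]
We write $e_k:=\nabla\Phi_k(p_k)/|\nabla\Phi_k(p_k)|$.

Let $b_0,\dots,b_{n-2}$ be the standard basis of $\R^{n-1}$. Since $n\ge4$, we can set
\[
a_k:=\cos(1/k)\,b_1+\sin(1/k)\,b_2\qquad(k\ge1).
\]
Let $D_k$ be the closed unit disc in the plane spanned by $b_0$ and $a_k$. For $1\le i\le n-2$, let $D^i$ be the closed unit disc in the plane spanned by $b_0$ and $b_i$. Denote their boundary circles by $\gamma_k$ and $\gamma^i$. Let $\cD$ be the union of all these discs, and let $\cD_k$ be the union of all of them except $D_k$. These sets are compact, because $D_k\to D^1$, and $a_k\notin\cD_k$. So we can choose $\delta_k\in(0,\frac12)$ with
\[
\langle x,a_k\rangle\le1-\delta_k\qquad\text{for all }x\in\cD_k.
\]

The negative indices serve only to make the curvature positive almost everywhere. For every unit vector $a\notin\cD$ choose $\delta(a)\in(0,\frac12)$ with $\langle x,a\rangle\le1-\delta(a)$ on $\cD$. Countably many of the open sets $\{\langle x,a\rangle>1-\delta(a)/5\}$ cover $\mathbb S^{n-2}\setminus\cD$. Label the corresponding pairs $(a,\delta(a))$ as $(a_k,\delta_k)$, $k\le-1$. For these indices put $\Phi_k:=(1+h)/5$, a strictly convex function with values in $[\frac15,1]$.

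On the Riemannian product $\Omega\times\R^{n-1}$ consider the convex functions
\[
\ell_0(p,x):=h(p)-\tfrac12,\qquad
\ell_k(p,x):=\langle x,a_k\rangle-1+\delta_k\Phi_k(p)\quad(k\ne0).
\]
Write $\Omega_0:=\{h<\frac12\}$. By the choice of the numbers $\delta_k$,
\begin{equation}\label{e:inactive}
\begin{aligned}
\ell_l&\le0\quad\text{on }\Omega_0\times D^i&&\text{for all $i$ and all $l$},\\
\ell_l&\le0\quad\text{on }\Omega_0\times D_k&&\text{for all $k\ge1$ and all $l\ne k$}.
\end{aligned}
\end{equation}
Fix a smooth convex function $\psi:\R\to\R$ with $\psi=0$ on $(-\infty,0]$ and $\psi'>0$ on $(0,\infty)$. We define
\[
G(p,x):=|x|^2+\sum_{k\in\mathbb Z}\eps_k\,\psi\big(\ell_k(p,x)\big),\qquad M:=\{G=1\}.
\]
Here $\eps_0:=1/\psi(\frac14)$, and the other $\eps_k>0$ are so small that the series converges with all its derivatives on compact sets. Thus $G$ is smooth and convex. By \eqref{e:inactive}, $\Omega_0\times\{b_0\}\subset M$. We set
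\[
Q_j:=(q_j,b_0),\qquad K_j:=M\cap\big(\{q_j\}\times\R^{n-1}\big).
\]

\subsection{Proof of Theorem \ref{t:structure} \ref{T1}}
On $M$ we have $|x|\le1$ and $h\le\frac34$. If $k\ne0$ and $\ell_k>0$, then $\langle x,a_k\rangle>\frac12$. Hence $\langle\nabla_xG,x\rangle\ge2|x|^2$, and $G=|x|^2+\eps_0\psi(\ell_0)$ where $|x|<\frac12$. At a point of $M$ with $x=0$ we thus have $h=\frac34$ and $\partial_tG<0$. So $\nabla G\ne0$ on $M$, and $M$ is a smooth hypersurface of dimension $n$. We give it the induced metric.

The set $\{h\le\frac34\}$ is closed in $\R^2$, so $M$ is closed in $\R^{n+1}$. Since $\frac12\le N\le1$, it follows that $M$ is complete. The function $t$ is proper on $M$, so the sets $K_j$ are compact and $(Q_j)$ diverges. The set $\{h\le\frac34\}$ is connected, since $h$ decreases in $t$ and increases in $|y|$. The projection of $M$ onto it is proper, and each fiber is a point or the boundary of a convex body in $\R^{n-1}$. Hence $M$ is connected.

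The second fundamental form of $M$ is the restriction of $D^2G/|\nabla G|\ge0$, and $\Omega\times\R^{n-1}$ has nonnegative sectional curvature. By the Gauss equation, so does $M$. At a point of $M$ with $|x|<1$, some $\ell_k$ is positive, and then
\[
D^2G\ge2|dx|^2+\eps_k\psi'(\ell_k)D^2\ell_k>0,
\]
because $h$ and all the $\Phi_k$ are strictly convex. So all sectional curvatures at such a point are positive. At a point of $M$ with $|x|=1$ we have $\ell_k\le0$ for all $k$, and the negative indices force $x\in\cD$. Thus the closed set $M\cap\{|x|=1\}$ lies in the product of $\Omega$ with countably many circles, and its Hausdorff dimension is at most $3$.

By Perelman's theorem \cite{P}, a connected complete noncompact $n$-manifold of nonnegative sectional curvature, with all sectional curvatures positive at one point, is diffeomorphic to $\R^n$. \qed

\subsection{Proof of Theorem \ref{t:structure} \ref{T2}}
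The vertical lines of $\Omega$ are geodesics with arc length $y$. So for large $t_0$ the slice $M\cap\{t=t_0\}$ is the boundary of a Euclidean convex body, contained in the ball of radius $2$ of the $(y,x)$-space. The nearest point projection maps the sphere of radius $2$ onto this boundary and is $1$-Lipschitz. Hence the slice has diameter at most $2\pi$ in $M$.

Let $u$ be convex and not an exhaustion. Then $u\le c_0$ along a divergent sequence $(z_i)$, for some $c_0$. A subsequence of the minimizing segments from $z_1$ to $z_i$ converges to a ray $\sigma$ on which $u\le c_0$. Since $t$ is proper, $\sigma$ meets every slice with $t_0$ large. So there is $R$ such that every point of $M$ is within distance $R$ of $\sigma$.

Suppose that $u$ is not constant. Then it is unbounded above, since $M$ is complete. For $c>c_0$, the set $\{u\le c\}$ is closed and totally convex, and it has nonempty interior and nonempty boundary. In nonnegative curvature, the distance $\varrho$ to the boundary of such a set is concave along the geodesics contained in it \cite[Theorem 1.10]{CG}. So $\varrho\circ\sigma$ is concave and nonnegative on $[0,\infty)$, hence nondecreasing. A point where $u>c$ is within distance $R$ of some $\sigma(s)$, and therefore
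\[
\varrho(z_1)\le\varrho(\sigma(s))\le R.
\]
Thus $u$ takes the value $c$ on the closed ball of radius $R$ around $z_1$. For large $c$ this is absurd. \qed

\section{The gradient constraint}\label{s:constraint}

\subsection{The constraint imposed by one circle}
The surface $\Omega_0\times\{b_0\}\subset M$ is totally geodesic in the product, hence in $M$. So if $u$ is convex on an open subset of $M$, then
\[
v(p):=u(p,b_0)
\]
is convex on the open subset of $\Omega_0$ where it is defined. At points where all $\ell_l$ are nonpositive we have $G=|x|^2$ and $\nabla G=(0,2x)$. By \eqref{e:inactive}, for $p\in\Omega_0$ the following circles are therefore closed geodesics of $M$ through $(p,b_0)$:
\begin{equation}\label{e:closed}
\{p\}\times\gamma^i\quad\text{for every }i,\qquad
\{p\}\times\gamma_k\quad\text{if $k\ge1$ and }\Phi_k(p)\le0.
\end{equation}

\begin{lemma}\label{l:constraint}
Let $k\ge1$ and let $u$ be convex in a neighborhood of $\{p_k\}\times\gamma_k$ in $M$. Then
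\[
v(p_k-se_k)\ge v(p_k)\qquad\text{for all small }s\ge0.
\]
\end{lemma}

\begin{proof}
Recall that the metric of $\Omega$ is Euclidean near $p_k$. Let $p=p_k+\rho e_k$ with $\rho>0$ small, so that $\Phi_k(p)>0$. Put $e:=\nabla\Phi_k(p)/|\nabla\Phi_k(p)|$.

\emph{Step 1. A closed curve that bends to one side.} By \eqref{e:inactive}, the set $M\cap(\{p\}\times D_k)$ is the plane curve
\[
|x|^2+\eps_k\psi(\ell_k(p,x))=1.
\]
The left-hand side is a proper, strictly convex function on the plane of $D_k$, and it vanishes at $x=0$. So this is a smooth closed curve with curvature $\kappa>0$. Let $c$ be its arc length parametrization and $\mathbf n$ its outer normal in that plane. Along $c$,
\[
\nabla G=\big(\eps_k\delta_k\psi'(\ell_k)\nabla\Phi_k(p),\ 2x+\eps_k\psi'(\ell_k)a_k\big),
\]
and the second component is a positive multiple of $\mathbf n$. So the unit normal of $M$ along $c$ is
\[
\nu=(\sin\phi\;e,\ \cos\phi\;\mathbf n),\qquad0\le\phi<\pi/2,
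\]
where $\phi>0$ exactly where $\ell_k>0$. The function $\phi$ is not identically zero. Otherwise $c$ would be the unit circle and $\ell_k\le0$ would hold on it, whereas $\ell_k(p,a_k)>0$.

The vector $\tau:=(\cos\phi\;e,-\sin\phi\;\mathbf n)$ is tangent to $M$, and $(0,\mathbf n)=\cos\phi\;\nu-\sin\phi\;\tau$. The acceleration of $c$ in the product is $(0,-\kappa\mathbf n)$. Its acceleration in $M$ is the tangential part,
\begin{equation}\label{e:acc}
D_{\dot c}\dot c=\kappa\sin\phi\;\tau.
\end{equation}
On $c$ we have $\ell_k\le\delta_k\Phi_k(p)$, and this bound tends to $0$ with $\rho$. Hence, as $\rho\to0$, we have $|x|\to1$ and $\tau\to(e_k,0)$ uniformly on $c$. In particular $c$ lies in the domain of $u$ for small $\rho$.

\emph{Step 2. At some point of $c$, some subgradient $\xi$ of $u$ satisfies $\langle\xi,\tau\rangle\le0$.} Suppose not, and put $w:=u\circ c$. In normal coordinates at $c(s)$,
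\[
c(s\pm\delta)=\pm\delta\,\dot c+\tfrac12\delta^2D_{\dot c}\dot c+O(\delta^3).
\]
If $\xi$ is a subgradient at $c(s)$, then \eqref{e:acc} gives
\[
\liminf_{\delta\to0}\frac{w(s+\delta)+w(s-\delta)-2w(s)}{\delta^2}\ge\kappa\sin\phi\,\langle\xi,\tau\rangle\ge0.
\]
By Schwarz's criterion, a continuous function for which this lower limit is nonnegative at every point is convex. Being periodic, $w$ is constant. But the last inequality is strict where $\phi>0$, a contradiction.

\emph{Step 3. The limit $\rho\to0$.} Passing to a subsequence, we find $x\in\gamma_k$ and a subgradient $\xi$ of $u$ at $(p_k,x)$ with $\langle\xi,(e_k,0)\rangle\le0$. For small $s\ge0$ we have $\Phi_k(p_k-se_k)\le0$. So the geodesic $s\mapsto(p_k-se_k,x)$ of the product lies in $M$, and it is a geodesic of $M$. The subgradient inequality gives
\[
u(p_k-se_k,x)\ge u(p_k,x).
\]
Since $u$ is constant on the closed geodesics \eqref{e:closed}, we may replace $x$ by $b_0$ on both sides.
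\end{proof}

\subsection{Proof of Theorem \ref{t:structure} \ref{T3} and \ref{T4}}
Let $u$ be convex in a neighborhood of $K_j$. Since the projection $M\to\Omega$ is proper, this neighborhood contains $M\cap(B\times\R^{n-1})$ for some open disc $B\subset B_j$ centered at $q_j$. If $u$ is defined on all of $M$, we take $B=B_j$. The function $v$ is convex on the Euclidean disc $B$.

If $p_k\in B$, then Lemma \ref{l:constraint} and the convexity of $v$ give
\[
v(p_k-se_k)\ge v(p_k)\qquad\text{for \emph{all} $s\ge0$ with }p_k-se_k\in B.
\]
The range of $s$ no longer depends on $\Phi_k$, so we can pass to the limit along the sequences of Proposition \ref{p:strip}(c). We obtain
\[
v(p+w)\ge v(p)\qquad\text{whenever }w\perp p-q_j\text{ and }p+w\in B.
\]
This holds first for $p$ in a dense subset of $\Sigma_j\cap B$, and then for all $p\in\Sigma_j\cap B$ by continuity. Hence, in polar coordinates centered at $q_j$, the angular derivative of $v$ vanishes at every point of $\Sigma_j\cap B$ where $v$ is differentiable. Since $v$ is locally Lipschitz, it depends only on $|p-q_j|$ on this sector. The projection $M\to\Omega$ is $1$-Lipschitz, so $|p-q_j|$ is the distance in $M$ from $Q_j$ to $(p,b_0)$. This proves \ref{T3}, for the sector $\Sigma_j\times\{b_0\}$.

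Suppose now that $u$ is differentiable at $Q_j$. Then the linear form $dv(q_j)$ is constant on an arc of unit vectors, so it is zero. By \eqref{e:closed}, $du(Q_j)$ also vanishes on $(0,b_1),\dots,(0,b_{n-2})$. These vectors and $T_{q_j}\Omega$ span $T_{Q_j}M$. Hence $\nabla u(Q_j)=0$, which proves \ref{T4}. \qed

\end{document}
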